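# Sharp rates and central limit theorems for Wasserstein barycenters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unregularized barycenter of $n$ independent random probability measures on a ball of $\mathbb R^d$, assuming only that a bounded density occurs with positive probability. The empirical barycenter converges at rate $n^{-1/2}$ in $W_1$. For almost every population it satisfies a Gaussian central limit theorem in the $W_1$ norm. In $W_p$ the optimal rate is $n^{-1/(2p)}$ when $d\ge2$, even for populations of finitely many smooth positive densities. Hence the $L^2$ central limit theorem conjectured by Agueh and Carlier fails for smooth data. We prove that it does hold in the bi-Lipschitz deformation model.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be the closed ball of radius $R$ centered at $0$, and let $\mathcal X=\mathcal P(\Omega)$ carry the weak topology. A *population* is a Borel probability measure $P$ on $\mathcal X$. Its *barycenters* [1] are the minimizers over $\mathcal X$ of
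$$F_P(\nu)=\int \ell(\nu,\rho)\,dP(\rho),\qquad \ell=\tfrac12W_2^2 .$$
Define
$$\kappa(\rho)=\frac1{d\,|\Omega|\,\|\rho\|_\infty}\in[0,1],\qquad \kappa_P=\int\kappa\,dP,$$
with $\kappa(\rho)=0$ if $\rho$ has no bounded density. Call $P$ *admissible* if $\kappa_P>0$. This is exactly assumption $(H_0)$ of Carlier, Guérin and Mérigot [8]. An admissible $P$ has a unique barycenter $\mu_P$.

Let $\rho_1,\rho_2,\dots$ be independent with law $P$. Put $P_n=\frac1n\sum_{i\le n}\delta_{\rho_i}$, and let $\mu_n$ be a measurably chosen barycenter of $P_n$. Then $\mu_n\to\mu_P$ [14]. We determine the size and the law of the error.

### Previous results

*Rates.* Le Gouic, Paris, Rigollet and Stromme [15], following [3], proved the rate $n^{-1/2}$ in $W_2$ when the Brenier potentials from $\mu_P$ satisfy $aI\le D^2u\le bI$ with $b-a<1$. This is a hypothesis on the unknown barycenter. Under hypotheses on $P$ alone, Carlier, Delalande and Mérigot [6] obtained $\mathbb EW_2(\mu_n,\mu_P)\lesssim n^{-1/30}$. They require all densities to be bounded above and below on suitable domains.

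For admissible $P$, the paper [8] proves the sharp deterministic estimate $W_2(\mu_P,\mu_Q)\lesssim\mathcal W_1(P,Q)^{1/4}$, where $\mathcal W_1$ is the Wasserstein distance over $(\mathcal X,W_1)$. Since $\mathcal X$ is infinite dimensional, taking $Q=P_n$ gives no polynomial rate in general.

One may also observe each measure through only $m$ sample points, a problem raised in [5]. For a fixed finite family and $d\ge5$, [6] bounds the squared $W_2$ error by $m^{-1/(3d)}$. Faster rates for a smoothed estimator are known under strong convexity of the potentials [17].

*Limit laws.* Let $T_n$ be the optimal map from $\mu_P$ to $\mu_n$. Agueh and Carlier [2] conjectured a central limit theorem for $\sqrt n(T_n-\mathrm{id})$ in $L^2(\mu_P)$ and proved it in special cases. Central limit theorems are known in dimension one [2, 20], for Gaussian measures [2, 13], and for regularized barycenters [7, 16]. I know of no general result for unregularized barycenters when $d\ge2$.

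### Results

**Theorem 1 (rates).** *For every admissible $P$ and every $n\ge1$,*
$$\mathbb E\,[F_P(\mu_n)-F_P(\mu_P)]\le\frac{20R^2}{\kappa_P\,n},\qquad \mathbb E\,W_1^2(\mu_n,\mu_P)\le\frac{40R^2}{\kappa_P^2\,n}.$$
*Consequently $\mathbb E\,W_p^p(\mu_n,\mu_P)\le4(2R)^p\kappa_P^{-1}n^{-1/2}$ for $1\le p<\infty$.*

*If each $\rho_i$ is replaced by the empirical measure of $m$ independent draws from it, any resulting barycenter $\mu_{n,m}$ satisfies*
$$\mathbb E\,W_1^2(\mu_{n,m},\mu_P)\le C_dR^2\Big(\frac1{\kappa_P^2n}+\frac{\varepsilon_m}{\kappa_P}\Big).$$
*Here $\varepsilon_m$ is $m^{-2/d}$ for $d\ge5$, $m^{-1/2}\log(m+1)$ for $d=4$, and $m^{-1/2}$ for $d\le3$.*

Let $\mathcal F$ be the completion of the signed measures of mass zero on $\Omega$ under the norm $\|\xi\|=\sup_{\operatorname{Lip}f\le1}\langle f,\xi\rangle$. It is a separable Banach space, and $\|\mu-\nu\|=W_1(\mu,\nu)$.

To define "almost every population", fix a refining sequence $(\mathcal A_j)_{j\ge1}$ of finite Borel partitions of $\mathcal X$ that generates the Borel σ-field. The *$j$-slice* through $P$ consists of the populations $\sum_Aq_AP(\cdot\,|A)$. Here $A$ runs over the cells of $\mathcal A_j$ with $P(A)>0$, and $q$ runs over the open simplex. We identify the slice with this simplex.

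A property holds for *almost every population* if it holds outside $\bigcup_j\mathcal N_j$, where $\mathcal N_j$ is Borel and meets every $j$-slice in a Lebesgue-null set (the empty set if the slice is a point). Such a property holds:

* for Lebesgue-almost every choice of weights on any given finite family of measures;
* almost surely under any Dirichlet process;
* almost surely for the normalization of $e^\theta P_0$, where $P_0$ is any given population, $\theta=\sum_j\sum_{A\in\mathcal A_j}\gamma_{j,A}1_A$, and the $\gamma_{j,A}$ are independent and uniform on $[-\varepsilon2^{-j},\varepsilon2^{-j}]$.

Indeed, in each case the masses of the cells have an absolutely continuous law given the slice.

**Theorem 2 (central limit theorem).** *For almost every admissible $P$, the sequence $\sqrt n(\mu_n-\mu_P)$ converges in law in $\mathcal F$ to a centered Gaussian element $Z$. In particular $\sqrt n\,W_1(\mu_n,\mu_P)$ converges in law to $\|Z\|$.*

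*Moreover, for every Lipschitz $f$ there is a $P$-centered function $\iota_f$ with $|\iota_f|\le4R\operatorname{Lip}(f)/\kappa_P$ and*
$$\sqrt n\,\langle f,\mu_n-\mu_P\rangle=n^{-1/2}\sum_{i\le n}\iota_f(\rho_i)+o_{\mathbb P}(1).$$

The theorem does not identify the exceptional populations. They do exist: Section 6 gives one with three atoms.

**Theorem 3 (sharpness, and failure of the Agueh–Carlier conjecture).** *Let $d\ge2$. There are finitely many strictly positive densities $\rho^1,\dots,\rho^k\in C^\infty(\Omega)$ such that, for a set of weights $q$ of positive measure, $P=\sum_iq_i\delta_{\rho^i}$ has the following properties.*

1. *The support of $\mu_P$ is disconnected.*
2. *For $1\le p<\infty$,*
$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\mathbb P\big(W_p(\mu_n,\mu_P)\le\delta\, n^{-1/(2p)}\big)=0 .$$
3. *No estimator has expected $W_p$ error $o(n^{-1/(2p)})$ uniformly over a neighborhood of $q$.*

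*In particular $\sqrt n\,\|T_n-\mathrm{id}\|_{L^2(\mu_P)}=\sqrt n\,W_2(\mu_n,\mu_P)$ tends to infinity in probability.*

Part 1 strengthens the observation of Santambrogio and Wang [21] that convexity of supports is not preserved.

For the last result, let $\mu\in\mathcal X$ be absolutely continuous. Let $\mathcal T$ be the closure of $\nabla C_c^\infty(\mathbb R^d)$ in $L^2(\mu;\mathbb R^d)$, with orthogonal projection $\Pi$.

**Theorem 4 (the conjecture holds for bi-Lipschitz deformations).** *Suppose the population $P$ is the law of $(\nabla u)_\#\mu$, where $u$ is a random function on $\mathbb R^d$ with $\mathbb E\nabla u=\mathrm{id}$ and $aI\le D^2u\le bI$ for constants $0<a\le b$. Let $H_u$ be the inverse of the operator $\Pi(D^2u)^{-1}$ on $\mathcal T$, and let $H=\mathbb EH_u$. Then $\mu$ is the unique barycenter of $P$, and in $L^2(\mu)$*
$$\sqrt n\,(T_n-\mathrm{id})=H^{-1}\Big(n^{-1/2}\sum_{i\le n}(\nabla u_i-\mathrm{id})\Big)+o_{\mathbb P}(1).$$
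*Hence the left side converges in law to a centered Gaussian.*

### Method and credit

The starting point is that $\ell(\cdot,\rho)$ is strongly convex in the $W_1$ norm, inequality (4) below. With a constant exponential in $d$, this also follows from Ford's $L^1$ extension [10] of Mérigot's estimates [19]. Our proof uses soft Legendre transforms, as in [8, 12], and gives a local version that we need. Theorem 1 then follows by the replace-one argument of [22], which was used for barycenters in [6].

Theorem 2 requires two further steps. Section 4 proves differentiability of the barycenter in $\mathcal F$, a space in which Rademacher's theorem fails. Section 5 reduces sampling to a finite-dimensional change of weights, although $P_n$ may be singular with respect to $P$.

## 2. Duality and strong convexity

Let $\mathcal U$ be the set of convex $R$-Lipschitz functions on $\mathbb R^d$ vanishing at $0$. It is convex, and compact for locally uniform convergence. For continuous $u$, put
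$$u^*(y)=\max_{x\in2\Omega}\,(x\cdot y-u(x)).$$
Let $\mathcal C(\nu,\rho)$ be the maximum of $\int x\cdot y\,d\pi$ over couplings of $\nu$ and $\rho$. Define the duality gap
$$G(\nu,\rho,u)=\langle u,\nu\rangle+\langle u^*,\rho\rangle-\mathcal C(\nu,\rho)\ge0 .$$
It is jointly continuous and convex in $u$. By Kantorovich duality its minimum over $\mathcal U$ is zero. Expanding the square gives
$$\ell(\nu,\rho)-\ell(\mu,\rho)=\langle\tfrac12|x|^2-u,\nu-\mu\rangle+G(\nu,\rho,u)-G(\mu,\rho,u).\tag{1}$$
In particular $\ell(\cdot,\rho)$ is $2R$-Lipschitz for $W_1$.

We use the following form of barycenter duality (compare [1, 6]).

**Lemma 5.** *For every population $P$ there are a Borel map $\rho\mapsto u_\rho\in\mathcal U$ and a constant $c$ such that*
$$g:=\tfrac12|x|^2-\int u_\rho\,dP-c\ \ge0\quad\text{on }\mathbb R^d,\qquad K:=\{g=0\}\subset\Omega,$$
*and every barycenter $\mu$ satisfies $\operatorname{spt}\mu\subset K$ and $G(\mu,\rho,u_\rho)=0$ for $P$-a.e. $\rho$. Consequently*
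$$F_P(\nu)-F_P(\mu)=\langle g,\nu\rangle+\int G(\nu,\rho,u_\rho)\,dP(\rho).\tag{2}$$

*Proof.* Let $\Gamma$ range over the probability measures on $\mathcal X\times\mathcal U$ with first marginal $P$, and set
$$\Lambda(\nu,\Gamma)=\int\big[\langle\tfrac12|x|^2-u,\nu\rangle+\langle\tfrac12|y|^2-u^*,\rho\rangle\big]d\Gamma=F_P(\nu)-\int G(\nu,\rho,u)\,d\Gamma .$$
This function is continuous and biaffine on a product of compact convex sets, and $\sup_\Gamma\Lambda(\nu,\Gamma)=F_P(\nu)$. The minimax theorem gives $\Gamma$ with $\min_\nu\Lambda(\nu,\Gamma)=\min F_P$. So every barycenter $\mu$ minimizes $\Lambda(\cdot,\Gamma)$ and satisfies $\int G(\mu,\rho,u)\,d\Gamma=0$.

Let $u_\rho$ be the conditional mean of $u$ given $\rho$. By convexity, $G(\mu,\rho,u_\rho)=0$ a.e. Since $\mu$ minimizes $\Lambda(\cdot,\Gamma)$, it is carried by the minimizers in $\Omega$ of $\frac12|x|^2-\int u_\rho\,dP$. All minimizers of this function on $\mathbb R^d$ lie in $\Omega$, because $\int u_\rho\,dP$ is $R$-Lipschitz. Take $c$ to be the minimum value. Then (2) follows from (1). ∎

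Define, for a.e. $y$,
$$E_uf(y)=(u+f)^*(y)-u^*(y)+f(\nabla u^*(y))\ge0 .$$
If $\rho$ is absolutely continuous and $G(\mu,\rho,u)=0$, then $(\nabla u^*)_\#\rho=\mu$. Therefore
$$G(\nu,\rho,u)=G(\nu,\rho,u+f)+\langle f,\mu-\nu\rangle-\int E_uf\,d\rho.\tag{3}$$

**Lemma 6.** *Let $\pi_V$ be the projection onto a closed ball $V$ of radius $r$. If $f$ is $L$-Lipschitz and $f=f\circ\pi_V$, then for every continuous $u$ and every ball $B$,*
$$\int_BE_uf\,dy\le\tfrac12L^2\,r\,|\partial B| .$$

*Proof.* For $\varepsilon>0$ set
$$\phi_t(y)=\varepsilon\log\int_{2\Omega}e^{(x\cdot y-u(x)-tf(x))/\varepsilon}\,dx .$$
Let $X,X'$ be independent, with density proportional to the integrand. Let $x_V$ be the center of $V$. Projections satisfy $|\pi_Vx-\pi_Vx'|^2\le(\pi_Vx-\pi_Vx')\cdot(x-x')$, so
$$\partial_t^2\phi_t=\frac{\mathbb E(f(X)-f(X'))^2}{2\varepsilon}\le\frac{L^2}{2\varepsilon}\,\mathbb E\big[(\pi_VX-\pi_VX')\cdot(X-X')\big]=L^2\operatorname{div}_y\mathbb E[\pi_VX-x_V].$$
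The last vector field has norm at most $r$. The divergence theorem and Taylor's formula give
$$\int_B(\phi_1-\phi_0-\partial_t\phi_t|_{t=0})\,dy\le\tfrac12L^2r|\partial B| .$$
As $\varepsilon\to0$, $\phi_t\to(u+tf)^*$ locally uniformly. Where $u^*$ is differentiable, the maximizer defining it is unique, so $\partial_t\phi_t|_{t=0}=-\mathbb Ef(X)\to-f(\nabla u^*)$. Dominated convergence concludes. ∎

Apply Lemma 6 with $V=B=\Omega$, where $R|\partial\Omega|=d|\Omega|$. If $\kappa(\rho)>0$, then (3) and Kantorovich–Rubinstein duality give $G(\nu,\rho,u)\ge LW_1(\mu,\nu)-L^2/(2\kappa(\rho))$ for all $L\ge0$. Thus, for every $\rho$,
$$G(\mu,\rho,u)=0\quad\Longrightarrow\quad G(\nu,\rho,u)\ge\tfrac12\kappa(\rho)\,W_1^2(\mu,\nu).\tag{4}$$
By (2), every barycenter $\mu_P$ of any population $P$ satisfies
$$F_P(\nu)-F_P(\mu_P)\ge\tfrac12\kappa_PW_1^2(\nu,\mu_P).\tag{5}$$

Write $|P-Q|$ for the total mass of the variation of $P-Q$. The two nonnegative numbers $F_P(\mu_Q)-F_P(\mu_P)$ and $F_Q(\mu_P)-F_Q(\mu_Q)$ have sum at most $2R\,W_1(\mu_P,\mu_Q)|P-Q|$. With (5), this gives
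$$(\kappa_P+\kappa_Q)\,W_1(\mu_P,\mu_Q)\le4R|P-Q|,\qquad \kappa_P\,[F_P(\mu_Q)-F_P(\mu_P)]\le8R^2|P-Q|^2.\tag{6}$$

The maps $\nabla u_\rho$ may be discontinuous, but near $K$ they are Lipschitz on average. This is a quantitative relative of the second-order balance condition of [11]. Put $\omega_\rho(x,r)=\operatorname{diam}\partial u_\rho(\bar B(x,r))$.

**Lemma 7.** *For $x\in K$ and $r>0$, $\int\omega_\rho(x,r)\,dP(\rho)\le8d^2r$.*

*Proof.* Let $z_i=2r\sqrt d\,e_i$ and
$$\Sigma_\rho=\sum_{i=1}^d\,[u_\rho(x+z_i)+u_\rho(x-z_i)-2u_\rho(x)].$$
Since $g\ge0=g(x)$, we have $\int\Sigma_\rho\,dP\le\sum_i|z_i|^2=4d^2r^2$.

For $y\in\partial u_\rho(x)$, the convex function $z\mapsto u_\rho(x+z)-u_\rho(x)-y\cdot z$ takes values in $[0,\Sigma_\rho]$ on the convex hull of the points $\pm z_i$. This hull contains $\bar B(0,2r)$. So the subgradients of this function on $\bar B(0,r)$ have norm at most $\Sigma_\rho/r$, and $\omega_\rho(x,r)\le2\Sigma_\rho/r$. ∎

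## 3. Proof of Theorem 1

Let $\mu_n^{(i)}$ be the barycenter obtained after replacing $\rho_i$ by an independent copy $\rho_i'$. Put $S_n=\sum_{i\le n}\kappa(\rho_i)$. By (6),
$$W_1(\mu_n,\mu_n^{(i)})\le\min(2R,\,8R/S_n)\le10R/(1+S_n).$$
Since $s^\kappa\le1-\kappa(1-s)$ for $s,\kappa\in[0,1]$,
$$\mathbb E\frac1{1+S_n}=\int_0^1\mathbb E s^{S_n}\,ds\le\int_0^1(1-\kappa_P(1-s))^n\,ds\le\frac1{n\kappa_P}.$$
We have $\mathbb EF_{P_n}(\mu_n)\le F_P(\mu_P)$. Exchanging $\rho_i$ and $\rho_i'$ therefore gives
$$\mathbb E[F_P(\mu_n)-F_P(\mu_P)]\le\mathbb E[F_P(\mu_n)-F_{P_n}(\mu_n)]=\frac1n\sum_i\mathbb E[\ell(\mu_n,\rho_i')-\ell(\mu_n^{(i)},\rho_i')]\le\frac{20R^2}{\kappa_Pn}.$$
Now use (5) and $W_p^p\le(2R)^{p-1}W_1$.

Next let $\hat\rho_i$ be the empirical measure of $m$ draws from $\rho_i$, and put $\Delta_i=\sup_{\phi\in\mathcal U}|\langle\phi,\hat\rho_i-\rho_i\rangle|$. Bronshtein's entropy bound for convex functions and Dudley's inequality give the standard estimate $\mathbb E[\Delta_i\,|\,\rho_i]\le C_dR^2\varepsilon_m$; see [9].

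By duality, $|\mathcal C(\nu,\hat\rho_i)-\mathcal C(\nu,\rho_i)|\le\Delta_i$ for all $\nu$. Minimality of $\mu_{n,m}$ and (5) then give
$$\tfrac12\kappa_{P_n}W_1^2(\mu_{n,m},\mu_n)\le F_{P_n}(\mu_{n,m})-F_{P_n}(\mu_n)\le\frac2n\sum_i\Delta_i .$$
By Chebyshev's inequality, $\mathbb P(\kappa_{P_n}<\kappa_P/2)\le4/(n\kappa_P)$. On that event use $W_1\le2R$. The last claim follows from the triangle inequality. ∎

## 4. Differentiability of the barycenter

By (6), the barycenter is locally Lipschitz along each admissible slice. This alone does not give differentiability: the curve $t\mapsto\delta_{te_1}-\delta_0$ is Lipschitz in $\mathcal F$ and nowhere differentiable. The next lemma excludes this kind of concentration.

Regard $\mathcal F$ as a closed subspace of the bounded linear functionals on $C^1(\mathbb R^d)$ for the norm $\sup\{\xi(f):f\in C^1,\ \operatorname{Lip}f\le1\}$. By mollification this embedding is isometric.

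**Lemma 8.** *Let $P$ be admissible and $\mu=\mu_P$. Suppose that, as $t\downarrow0$,*
$$F_P(\nu_t)-F_P(\mu)=O(t^2),\qquad t^{-1}\langle f,\nu_t-\mu\rangle\to\xi(f)\quad\text{for all }f\in C^1(\mathbb R^d).$$
*Then $\xi\in\mathcal F$.*

*Proof.* **Step 1: a local bound.** Let $V_1,\dots,V_k$ be closed balls of radius $r<R/2$, with no point in more than $\beta$ of them. Let $f_i\in C^1$ be 1-Lipschitz and supported in $V_i$, and put $f=\sum_if_i$. We claim that
$$|\xi(f)|\le C\,(kr^d)^{1/2},\tag{7}$$
with $C$ independent of $k$, $r$, the balls and the $f_i$.

Use the notation of Lemma 5. If $V_i$ misses $K$, then $\mu(V_i)=0$, and $\nu_t(V_i)=O(t^2)$ by (2). Hence $\xi(f_i)=0$. So we may assume that each $V_i$ contains a point $x_i\in K$. In particular $V_i$ lies in the interior of $2\Omega$.

Choose $M$ such that $S=\{\rho:\|\rho\|_\infty\le M\}$ has mass $\alpha>0$. By Lemma 7, the set
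$$S^i=\{\rho\in S:\omega_\rho(x_i,2r)\le32d^2r/\alpha\}$$
has mass at least $\alpha/2$. For small real $\tau$ put
$$h_{i,\rho}=\tau\,\frac{1_{S^i}(\rho)}{P(S^i)}\,f_i,\qquad h_\rho=\sum_ih_{i,\rho},\qquad\text{so that}\quad\int h_\rho\,dP=\tau f .$$
Thus each $f_i$ is assigned only to measures whose potential is regular on $V_i$.

Fix $\rho\in S$ and write $u=u_\rho$. For any continuous $h$,
$$E_uh(y)=\max_{x\in2\Omega}\Big\{h(\nabla u^*(y))-h(x)-[u(x)+u^*(y)-x\cdot y]\Big\},\tag{8}$$
and the square bracket is nonnegative. At most $2\beta$ of the differences $h_{i,\rho}(\nabla u^*(y))-h_{i,\rho}(x)$ are nonzero. Hence
$$E_uh_\rho\le\sum_iE_u(2\beta h_{i,\rho}).$$

Let $\rho\in S^i$ and $h=2\beta h_{i,\rho}$. Its Lipschitz constant is at most $4\beta|\tau|/\alpha$, which is at most $r$ for small $\tau$. If $E_uh(y)>0$, then by (8) either $\nabla u^*(y)\in V_i$, or a maximizer $x$ lies in $V_i$. In the first case $y\in\partial u(V_i)$. In the second case $y-\nabla h(x)\in\partial u(x)$. In both cases $y$ is within distance $r$ of $\partial u(V_i)$.

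By the definition of $S^i$, $E_uh$ therefore vanishes outside a ball of radius $Cr$. Also $h=h\circ\pi_{V_i}$, so Lemma 6 gives $\int E_uh\,d\rho\le C\tau^2r^d$.

Now apply (3) with the function $h_\rho$, integrate in $\rho$, and use (2). For small $t$ and $\tau$,
$$Ct^2\ge\tau\langle f,\mu-\nu_t\rangle-C\tau^2kr^d .$$
Take $\tau=-\lambda t$, divide by $t^2$, and let $t\to0$. We get $\lambda\,\xi(f)\le C+C\lambda^2kr^d$ for all real $\lambda$, which proves (7).

**Step 2: removing the singular part.** By (5), $W_1(\nu_t,\mu)=O(t)$, so $|\xi(f)|\le C\max_\Omega|\nabla f|$. By the Hahn–Banach and Riesz theorems, $\xi(f)=\int\nabla f\cdot dJ$ for a finite vector measure $J$ on $\Omega$. Let $J=J^a+J^s$ be its Lebesgue decomposition. Given $\varepsilon>0$, choose a compact Lebesgue-null set $Y\subset\Omega$ with $|J^s|(\Omega\setminus Y)\le\varepsilon$.

Take a smooth partition of unity $(\chi_i)$ on $\mathbb R^d$ with $|\nabla\chi_i|\le C/r$, supported in balls $V_i$ of radius $r$ whose overlap is bounded in terms of $d$. Let $I$ index the balls that meet $Y$. Pick $z_i\in V_i\cap Y$ and put $\chi=\sum_I\chi_i$. Then $\chi=1$ on $Y$, and $|I|r^d\to0$ as $r\to0$. For 1-Lipschitz $f\in C^1$,
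$$\begin{aligned}\xi(f)={}&\xi\Big(\sum_I\chi_i\,(f-f(z_i))\Big)+\int(1-\chi)\nabla f\cdot dJ^s\\&+\int(1-\chi)\nabla f\cdot dJ^a-\sum_I\int(f-f(z_i))\nabla\chi_i\cdot dJ .\end{aligned}$$
By (7), the first line is at most $C(|I|r^d)^{1/2}+\varepsilon$ in absolute value.

Both terms of the second line define elements of $\mathcal F$. For the first, approximate $(1-\chi)J^a$ in $L^1$ by smooth fields compactly supported in the interior of $\Omega$. The second is a measure of mass zero. So $\xi$ is at distance at most $\varepsilon$ from $\mathcal F$, for every $\varepsilon>0$. ∎

**Proposition 9.** *On every slice of admissible populations, the barycenter is Fréchet differentiable in the $W_1$ norm at Lebesgue-almost every point, with derivative taking values in $\mathcal F$.*

*Proof.* Write $\mu_q$ for the barycenter at the point $q$ of the slice. Choose a countable set $\mathcal D$ of 1-Lipschitz $C^1$ functions, dense among such functions for the seminorm $\max_\Omega|\nabla f|$. By Rademacher's theorem, at a.e. $q$ all the functions $q\mapsto\langle f,\mu_q\rangle$, $f\in\mathcal D$, are differentiable. By (6) and density, the same then holds for all $f\in C^1$.

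By (6) and Lemma 8, these derivatives are given by a linear map $D(q)$ with values in $\mathcal F$. The map $D$ is locally bounded. It is strongly measurable, because $\mathcal F$ is separable and $\mathcal D$ is norming.

Fix $s$ larger than the dimension of the slice. Almost every $q$ is an $L^s$ Lebesgue point of $D$. At such a point, apply Morrey's inequality to the Lipschitz function $q'\mapsto\langle f,\mu_{q'}-\mu_q-D(q)(q'-q)\rangle$, and take the supremum over $f\in\mathcal D$. With $r=|q'-q|$,
$$\|\mu_{q'}-\mu_q-D(q)(q'-q)\|\le Cr\Big(\frac1{|B(q,r)|}\int_{B(q,r)}\|D-D(q)\|^s\Big)^{1/s}=o(r).\qquad∎$$

## 5. Proof of Theorem 2

### Stratified samples

Let $Q$ be admissible. Let $N=(N_A)_{A\in\mathcal A_j}$ be nonnegative integers with sum $n$ and $N_A\le2nQ(A)$. A *stratified sample* consists of $N_A$ draws from $Q(\cdot\,|A)$ for each cell $A$, all independent. Denote its empirical measure by $\hat Q$.

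Let $\mathcal E_{j,k,\varepsilon}$ be the set of admissible $Q$ such that, for all such $N$ with $n\ge k$,
$$\mathbb E\big[\kappa_{\hat Q}\,W_1(\mu_{\hat Q},\mu_Q)\big]\le\frac\varepsilon{\sqrt n}+2R\sum_A\Big|\frac{N_A}n-Q(A)\Big|.\tag{9}$$
The integrand is zero when $\hat Q$ is not admissible.

**Lemma 10.** *For every admissible $Q$ and every $\varepsilon>0$, we have $Q\in\bigcup_k\mathcal E_{j,k,\varepsilon}$ for all sufficiently large $j$.*

*Proof.* Take $u_\rho$, $g$ and $K$ from Lemma 5 for $Q$. Let $\mathcal H$ be the class of functions
$$h_{x,e,s}(\rho)=\frac{u_\rho(x+se)-u_\rho(x)}s,\qquad x\in K,\quad|e|=1,\quad0<s\le2R .$$
They are bounded by $R$. Put $w=\int u_\rho\,d(\hat Q-Q)$. From $F_{\hat Q}(\mu_{\hat Q})\le F_{\hat Q}(\mu_Q)$, (1), (4) and $\langle g,\mu_{\hat Q}-\mu_Q\rangle\ge0$, we get almost surely
$$\tfrac12\kappa_{\hat Q}W_1^2(\mu_{\hat Q},\mu_Q)\le\langle w,\mu_{\hat Q}-\mu_Q\rangle\le W_1(\mu_{\hat Q},\mu_Q)\sup_{h\in\mathcal H}|\langle h,\hat Q-Q\rangle| .$$
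The second inequality follows by integrating against an optimal $W_1$ coupling, since $\mu_Q$ is carried by $K$.

Let $\mathcal H_j=\{h-\mathbb E_Q[h\,|\,\mathcal A_j]:h\in\mathcal H\}$. For a stratified sample with arbitrary counts $N$, put
$$\Phi(N)=\mathbb E\sup_{h\in\mathcal H_j}\Big|\sum_ih(\rho_i)\Big| .$$
The left side of (9) is then at most
$$\frac{2\Phi(N)}n+2R\sum_A\Big|\frac{N_A}n-Q(A)\Big|.\tag{10}$$

*Bracketing.* Let $\delta$ be small. On the range $s\ge\delta$, the map $(x,e,s)\mapsto h_{x,e,s}$ is $C/\delta$-Lipschitz in the uniform norm. A $\delta^2$-net of parameters gives brackets of width $C\delta$.

For $s<\delta$, approximate $x$ and $e$ by points $x_0$ and $e_0$ of $\delta$-nets of $K$ and of the sphere. The mean value theorem for convex functions gives
$$|h_{x,e,s}(\rho)-h_{x_0,e_0,\delta}(\rho)|\le\omega_\rho(x_0,2\delta)+R\delta .$$
By Lemma 7 and $\omega_\rho\le2R$, the right side has $L^2(Q)$ norm at most $C\sqrt\delta$. Hence $\mathcal H$ is covered by $C\delta^{-C}$ brackets of $L^2(Q)$ size $\delta$.

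A bracket $[l,l']$ for $\mathcal H$ gives the bracket $[\,l-\mathbb E_Q[l'|\mathcal A_j],\ l'-\mathbb E_Q[l|\mathcal A_j]\,]$ for $\mathcal H_j$, of at most twice the size. So a bound of the same form holds for $\mathcal H_j$, uniformly in $j$.

*Independent samples.* The class $\mathcal H$ is totally bounded in $L^2(Q)$. Martingale convergence therefore gives numbers $\delta_j\to0$ with $\sup_{\mathcal H_j}\|h\|_{L^2(Q)}<\delta_j$. We apply the bracketing maximal inequality [23, Lemma 19.34] to the bounded centered class $\mathcal H_j$. For independent $\rho_i\sim Q$ it gives
$$\eta_j:=\limsup_{n\to\infty}\ \mathbb E\sup_{h\in\mathcal H_j}\Big|n^{-1/2}\sum_{i\le n}h(\rho_i)\Big|\le C\int_0^{\delta_j}\sqrt{1+\log N_{[\,]}(\delta,\mathcal H_j,L^2(Q))}\,d\delta .$$
Thus $\eta_j\to0$.

*Prescribed counts.* Every $h\in\mathcal H_j$ has mean zero on each cell. By Jensen's inequality, $\Phi$ is nondecreasing in each coordinate. Let $N'$ be the cell counts of $4n$ independent draws from $Q$. For large $n$, with probability at least $1/2$ we have $N'_A\ge2nQ(A)$ for all $A$. Hence, uniformly over $N$ with $N_A\le2nQ(A)$,
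$$\Phi(N)\le2\,\mathbb E\Phi(N')\le4\sqrt n\,(\eta_j+o(1)).$$
By (10), the conclusion holds whenever $8\eta_j<\varepsilon$. ∎

### The exceptional set

Let $\mathcal N_j$ consist of the admissible $P$ for which at least one of the following holds:

* the barycenter is not differentiable at $P$ along the $j$-slice;
* for some $k$ and some rational $\varepsilon>0$, $P$ belongs to $\mathcal E_{j,k,\varepsilon}$ but is not a Lebesgue density point of that set in its $j$-slice.

Populations whose $j$-slice is a point are not put in $\mathcal N_j$.

These sets are Borel. Indeed, $\kappa$ is upper semicontinuous, and $Q\mapsto\mu_Q$ is continuous on admissible populations by compactness and uniqueness. So (9) is a Borel condition on $Q$. Differentiability of a continuous map and the density condition can both be expressed using rational increments and radii.

By Proposition 9 and Lebesgue's density theorem, $\mathcal N_j$ is null in every $j$-slice.

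### Passing to the limit

Fix an admissible $P\notin\bigcup_j\mathcal N_j$. Let $D_j$ be the derivative of the barycenter at $P$ along the $j$-slice. For $\rho$ in a cell $A\in\mathcal A_j$ of positive mass, put
$$\iota_j(\rho)=D_j\big(P(\cdot\,|A)-P\big)\in\mathcal F .$$
The map $\iota_j$ is centered and takes finitely many values. By (6), $\|\iota_j\|\le4R/\kappa_P$.

Fix a rational $\varepsilon>0$. By Lemma 10, for every large $j$ there is $k$ with $P\in\mathcal E:=\mathcal E_{j,k,\varepsilon}$. Let $N$ be the cell counts of $\rho_1,\dots,\rho_n$, and put $P^N=\sum_A\frac{N_A}nP(\cdot\,|A)$. Then $|P^N-P|=O_{\mathbb P}(n^{-1/2})$.

Since $P$ is a density point of $\mathcal E$, a point of the slice at distance $r$ from $P$ is within distance $o(r)$ of a point of $\mathcal E$ in the slice. So we can choose $Q=Q(N)\in\mathcal E$, in the slice of $P$, with
$$|Q-P^N|=o_{\mathbb P}(n^{-1/2}).$$
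With probability tending to one, $N_A\le2nQ(A)$ for all $A$. Conditionally on $N$, the measure $P_n$ is distributed as a stratified empirical measure from $Q$, because $Q$ and $P$ have the same conditional laws on the cells. Since $\kappa_{P_n}\to\kappa_P$, (9) yields
$$\limsup_n\mathbb E\big[1\wedge\sqrt n\,W_1(\mu_n,\mu_Q)\big]\le2\varepsilon/\kappa_P .$$
By differentiability,
$$\mu_Q-\mu_P=D_j(P^N-P)+o_{\mathbb P}(n^{-1/2})=\frac1n\sum_{i\le n}\iota_j(\rho_i)+o_{\mathbb P}(n^{-1/2}).$$
As $\varepsilon$ was arbitrary,
$$\lim_{j\to\infty}\limsup_{n\to\infty}\ \mathbb E\Big[1\wedge\Big\|\sqrt n(\mu_n-\mu_P)-n^{-1/2}\sum_{i\le n}\iota_j(\rho_i)\Big\|\Big]=0.\tag{11}$$

For fixed $j$, the normalized sum converges in law to a finite-dimensional centered Gaussian $Z_j$. By (11), the laws of $\sqrt n(\mu_n-\mu_P)$ form a Cauchy sequence for the bounded Lipschitz metric, which is complete. Their limit is also the limit of the laws of $Z_j$, so it is a centered Gaussian law.

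Finally, the slices through $P$ are nested, so $D_{j+1}$ extends $D_j$. Hence $\langle f,\iota_j\rangle$ is a bounded martingale for every Lipschitz $f$. Let $\iota_f$ be its limit in $L^2(P)$. The stated expansion follows from (11). ∎

## 6. Counterexamples

### Proof of Theorem 3

By scaling we may take $R$ as large as we need. Let $\sigma$ be the uniform probability measure on the unit sphere.

**Step 1: a singular model.** The function $r\mapsto r^{-2}\int(r|\theta_1|-1)_+\,d\sigma(\theta)$ attains its maximum over $r>0$ at some $r_0>1$. Put $b=1/r_0$ and
$$u_\theta(x)=a\,(|x\cdot\theta|-b)_+,$$
where $a$ is chosen so that $\int u_\theta\,d\sigma(\theta)=\frac12$ on the unit sphere. By the choice of $r_0$,
$$\int u_\theta(x)\,d\sigma(\theta)\le\tfrac12|x|^2,\qquad\text{with equality if }|x|\in\{0,1\}.$$
Take $R\ge\max(a,1)$. For $0<s<1$ put $\nu_s=s\delta_0+(1-s)\sigma$, and let $P^s$ be the law of $(\nabla u_\theta)_\#\nu_s$ for $\theta\sim\sigma$. By (1), $\nu_s$ is a barycenter of $P^s$. The map $s\mapsto P^s$ is continuous.

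**Step 2: the gap in the support is stable.** Let $A=\{b/2\le|x|\le b\}$. We claim that $P^{1/2}$ has a weak neighborhood $\mathcal V$ such that no barycenter of any $Q\in\mathcal V$ has support meeting $A$.

Otherwise there are $Q_l\to P^{1/2}$, barycenters $\mu^l$ of $Q_l$, and points $x_l\in A\cap\operatorname{spt}\mu^l$. Let $\Gamma_l$ be the law of $(\rho,u_\rho)$ given by Lemma 5 for $Q_l$. By compactness we may assume that $\mu^l\to\mu$, $x_l\to x_\infty\in A$ and $\Gamma_l\to\Gamma$. Passing to the limit in Lemma 5 gives a function $g=\frac12|x|^2-\int u\,d\Gamma-c\ge0$ with
$$g(x_\infty)=0,\qquad\langle g,\mu\rangle=0,\qquad\int G(\mu,\rho,u)\,d\Gamma=0 .$$
Since $\nu_{1/2}$ is a barycenter of $P^{1/2}$, (1) gives
$$0\ge\langle g,\nu_{1/2}\rangle+\int G(\nu_{1/2},\rho,u)\,d\Gamma .$$
So for $\Gamma$-a.e. $(\rho,u)$ we have $G(\nu_{1/2},\rho,u)=0$ and $\rho=(\nabla u_\theta)_\#\nu_{1/2}$ for some $\theta$.

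The optimal map $\nabla u_\theta$ sends the band $\{|x|=1,\ |x\cdot\theta|<b\}$ to $0$. Therefore $u(x)+u^*(0)=0$ on this band, which means that $u$ attains its minimum over $2\Omega$ there. Since $d\ge2$, the closed convex hull of the band contains $\bar B(0,b)$. So the convex function $u$ is constant on $\bar B(0,b)$.

It follows that $g(x)=g(0)+\frac12|x|^2$ on $\bar B(0,b)$. This contradicts $g(x_\infty)=0$ and proves the claim. We may take $\mathcal V$ open and convex.

**Step 3: smoothing.** Fix a smooth function $f$ equal to $1$ on $\bar B(0,b/2)$ and to $0$ outside $B(0,b)$. Choose $s'\ne\frac12$ close to $\frac12$, and a small $\eta>0$, so that the two populations
$$(1-\eta)P^s+\eta\,\delta_{\nu_s},\qquad s\in\{\tfrac12,s'\},$$
lie in $\mathcal V$. Each has the unique barycenter $\nu_s$, and $\langle f,\nu_s\rangle=s$.

Approximate both populations by finitely supported populations of smooth positive densities. After another small perturbation, both approximations give positive weight to every member of one family $\rho^1,\dots,\rho^k$.

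Let $\mathcal O$ be the convex, relatively open set of positive weights $q$ with $\sum_iq_i\delta_{\rho^i}\in\mathcal V$. Write $\mu_q$ for the barycenter and put $I(q)=\langle f,\mu_q\rangle$. Limits of barycenters are barycenters, so $I$ is nonconstant on $\mathcal O$ if the approximations are close enough. By (6), $I$ is Lipschitz. Hence $I$ has a nonzero derivative on a subset of $\mathcal O$ of positive measure. Fix $q$ in this subset.

**Step 4: conclusion.** The number $I(q)$ is the mass of $\mu_q$ enclosed by the empty shell $A$. Since $0\le I\le1$ and the derivative at $q$ is nonzero, $0<I(q)<1$. This proves part 1.

For $q'\in\mathcal O$, any coupling of $\mu_q$ and $\mu_{q'}$ moves mass at least $|I(q')-I(q)|$ across $A$. Thus
$$W_p^p(\mu_{q'},\mu_q)\ge(b/2)^p\,|I(q')-I(q)|.\tag{12}$$
Let $\hat q_n$ be the empirical weights. By the multinomial central limit theorem and the delta method, $\sqrt n\,(I(\hat q_n)-I(q))$ converges to a nondegenerate Gaussian. With (12), this proves part 2.

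For part 3, take $q'=q+n^{-1/2}h$, where $h$ is a direction in which the derivative of $I$ is nonzero. By (12), the two barycenters are at $W_p$ distance at least $cn^{-1/(2p)}$. The $\chi^2$ divergence between the laws of the two samples of size $n$ stays bounded. Le Cam's two-point bound gives the claim. ∎

### An exceptional population for Theorem 2

In the plane, with $R$ large, let $Y$ be uniform on $[0,1]^2\cup[-1,0]^2$, with law $\rho^0$. Let $\rho^\pm=\frac12(\delta_{a_\pm}+\delta_{-a_\pm})$ with $a_\pm=(10,\pm1)$. Consider weights $(q_0,q_+,q_-)$ near $(\frac13,\frac13,\frac13)$, and put $v=q_+a_++q_-a_-$.

By the multimarginal formulation [1], the barycenter is the law of $q_0Y+q_+Y_++q_-Y_-$ for a coupling that maximizes its second moment. The choice $Y_\pm=\operatorname{sign}(Y\cdot v)\,a_\pm$ maximizes the norm pointwise, and it has the correct marginals by symmetry. So $\mu_q$ is the law of $q_0Y+\operatorname{sign}(Y\cdot v)\,v$.

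Take a smooth $f$ equal to $x_2$ on $\{x_1\ge1\}$ and to $0$ on $\{x_1\le-1\}$. Direct integration gives
$$\langle f,\mu_q\rangle=\frac{q_0}4+\frac{v_2}2-\frac{q_0}3\max\Big(0,-\frac{v_2}{v_1}\Big).$$
At equal weights $v_2=0$. So $\sqrt n\langle f,\mu_n-\mu_P\rangle$ has a limit law with strictly negative mean, and the conclusion of Theorem 2 fails.

## 7. Proof of Theorem 4

In this section $u^*$ is the usual Legendre transform on $\mathbb R^d$. Identities (1), (3) and (8) remain valid. The measure $\mu_n$ minimizes $F_{P_n}$ among all measures with finite second moment, because projection onto $\Omega$ does not increase $F_{P_n}$. Norms and inner products of vector fields are those of $L^2(\mu)$.

Normalize $u(0)=0$. Write $t=n^{-1/2}$, $\mu[z]=(\mathrm{id}+z)_\#\mu$, $v_n=(T_n-\mathrm{id})/t$, and
$$G_u(\nu)=G(\nu,(\nabla u)_\#\mu,u)=\min_{X\sim\mu,\,X'\sim\nu}\mathbb E\big[u(X')-u(X)-\nabla u(X)\cdot(X'-X)\big].$$
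This lies between $\frac a2W_2^2(\mu,\nu)$ and $\frac b2W_2^2(\mu,\nu)$. By (1), $F_P(\nu)-F_P(\mu)=\mathbb EG_u(\nu)$, so $\mu$ is the unique barycenter. Note also that $a\le H_u\le b$.

Put $h_n=t\sum_i(u_i-\frac12|x|^2)$ and $Z_n=\nabla h_n$. By (1), $\mu_n$ minimizes
$$J_n(\nu)=\frac1n\sum_it^{-2}G_{u_i}(\nu)-t^{-1}\langle h_n,\nu-\mu\rangle .$$
The fields $\nabla u_i$ are uniformly bounded and uniformly Lipschitz on $2\Omega$, so $(Z_n)$ is tight in $C(2\Omega;\mathbb R^d)$ [23, Example 19.7]. From $J_n(\mu_n)\le0$ we get $\|v_n\|\le2\|Z_n\|_\infty/a=O_{\mathbb P}(1)$. Equicontinuity then gives
$$t^{-1}\langle h_n,\mu_n-\mu\rangle=\langle Z_n,v_n\rangle+o_{\mathbb P}(1).$$

**A coupling.** For every $z\in L^2(\mu;\mathbb R^d)$ there are couplings
$$X\sim\mu,\qquad X'\sim\mu[t\Pi z],\qquad X'=X+tz(X)+o_{L^2}(t).\tag{13}$$
Indeed, $w=z-\Pi z$ satisfies $\operatorname{div}(w\mu)=0$. The superposition principle [4, Theorem 8.2.1] gives a random curve with $X_s\sim\mu$ for all $s$ and $\dot X_s=w(X_s)$. For any $\zeta\in L^2(\mu)$, the map $s\mapsto\zeta(X_s)$ is continuous in $L^2$, by approximation of $\zeta$ with bounded continuous functions. Take $X=X_0$ and $X'=X_t+t\,\Pi z(X_t)$.

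**Upper bound.** Fix $v\in\nabla C_c^\infty$. Apply (13) to $z=(D^2u)^{-1}H_uv$, for which $\Pi z=v$. Since $u$ is twice differentiable $\mu$-a.e., dominated convergence gives
$$\limsup_{t\to0}t^{-2}G_u(\mu[tv])\le\tfrac12\langle z,D^2u\,z\rangle=\tfrac12\langle v,H_uv\rangle .$$
The quantities $t^{-2}G_u(\mu[tv])$ are bounded by $b\|v\|^2/2$. Averaging over the sample therefore gives
$$J_n(\mu_n)\le J_n(\mu[tv])\le\tfrac12\langle v,Hv\rangle-\langle Z_n,v\rangle+o_{\mathbb P}(1).\tag{14}$$

**Lower bound.** Let $f\in C_c^\infty$ and $\rho=(\nabla u)_\#\mu$. At points $x$ where $u$ is twice differentiable,
$$\nabla(u-tf)^*(\nabla u(x))=x+t(D^2u)^{-1}\nabla f(x)+o(t),$$
$$E_u(-tf)(\nabla u(x))=\tfrac12t^2\,\nabla f\cdot(D^2u)^{-1}\nabla f(x)+o(t^2).$$
The remainders are $O(t)$ and $O(t^2)$ uniformly in $x$ and $u$. By (13), the measure $\mu'=(\nabla(u-tf)^*)_\#\rho$ is within $W_2$ distance $o(t)$ of $\mu[tH_u^{-1}\nabla f]$.

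For small $t$, the function $u-tf$ is $\frac a2$-strongly convex, so $G(\nu,\rho,u-tf)\ge\frac a4W_2^2(\nu,\mu')$. Inserting this in (3) gives
$$t^{-2}G_u(\nu)\ge\frac a{8t^2}W_2^2(\nu,\mu[tv])+\frac{\langle f,\nu-\mu\rangle}t-\frac12\langle\nabla f,H_u^{-1}\nabla f\rangle-\frac a4\|H_u^{-1}\nabla f-v\|^2-o(1).$$
The last term is independent of $\nu$ and bounded uniformly in $u$.

Choose a measurable map $u\mapsto f_u\in C_c^\infty$ with finitely many values such that $\mathbb E\|\nabla f_u-H_uv\|^2\le\varepsilon^2$. Apply the last inequality with $\nu=\mu_n$, $u=u_i$ and $f=f_{u_i}$, and average over $i$. Let $n\to\infty$ and then $\varepsilon\to0$, using $\|v_n\|=O_{\mathbb P}(1)$. We obtain
$$J_n(\mu_n)\ge\frac a{8t^2}W_2^2(\mu_n,\mu[tv])+\langle Hv-Z_n,v_n\rangle-\tfrac12\langle v,Hv\rangle-o_{\mathbb P}(1).\tag{15}$$

**Conclusion.** For small $t$ we have $\mathrm{id}+tv=\nabla\psi$ with $\frac12I\le D^2\psi\le2I$. The gap $\psi(x)+\psi^*(y)-x\cdot y$ lies between $\frac14|y-\nabla\psi(x)|^2$ and $|y-\nabla\psi(x)|^2$. The map $T_n$ minimizes its integral among couplings of $\mu$ and $\mu_n$. As in [18], it follows that
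$$t^2\|v_n-v\|^2\le4W_2^2(\mu_n,\mu[tv]).$$
Combining this with (14) and (15) gives
$$\tfrac a{32}\|v_n-v\|^2\le\langle Z_n-Hv,\,v_n-v\rangle+o_{\mathbb P}(1).$$
Hence, for every fixed $v\in\nabla C_c^\infty$,
$$\|v_n-H^{-1}Z_n\|\le(1+32b/a)\,\|v-H^{-1}Z_n\|+o_{\mathbb P}(1).$$
The sequence $H^{-1}Z_n$ is tight in $\mathcal T$. Letting $v$ run through finite nets of compact subsets of $\mathcal T$ gives $\|v_n-H^{-1}Z_n\|=o_{\mathbb P}(1)$. The central limit theorem in Hilbert space finishes the proof. ∎
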